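\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\title[Smooth Slicings]{Positive Scalar Curvature and Smooth Slicings down to Dimension Eleven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Sig}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

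\begin{document}

\begin{abstract}
We show that the descent of positive scalar curvature along minimizing hypersurfaces can be started in any dimension and ended on a smooth manifold of any dimension from two to eleven. Precisely, if $M^n$ is closed and oriented with positive scalar curvature and $2\le k\le 11$, then the cap product of $[M]$ with any $n-k$ classes in $H^1(M,\Z)$ is represented by a closed $k$-manifold of positive scalar curvature. For unrestricted $n$, Schoen and Yau obtained this for $k=2$, and the recent singular descent schemes reach $k\le 6$. The case $k=11$ is new already for $n=12$. As an application we prove stability under products with tori, and the Rosenberg--Stolz conjectures, for closed manifolds of dimension $5$ to $10$ and for two classes of manifolds of dimension $11$. The case $k\ge 12$ is left open.
\end{abstract}

\maketitle

\section{\bf Introduction}

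Let $M^n$ be a closed oriented manifold of positive scalar curvature. Every homology class of codimension one contains an area minimizer, and a smooth stable two-sided minimal hypersurface again admits positive scalar curvature. Schoen and Yau \cite{sy1} discovered that these two facts can be used over and over. As long as no singularities appear, the outcome is the following statement.
\begin{itemize}
\item[$(*)$] For any $\alpha_1,\ldots,\alpha_{n-k}\in H^1(M,\Z)$, the class
$\sigma_k=\alpha_{n-k}\cap\ldots\cap\alpha_1\cap[M]$ in $H_k(M,\Z)$ is represented by a closed $k$-manifold of positive scalar curvature.
\end{itemize}
This needs no spin structure and it detects torsion. T. Schick \cite{schick} used it to find an obstruction which the Dirac operator misses. It is also of a different nature from rational statements, such as the recent theorem that $M$ is rationally inessential \cite{openai}.

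Statement $(*)$ has been available in two ranges. In the first, $n$ is small. Minimizers are smooth for $n\le 7$, and they are smooth for generic metrics when $n\le 11$. This is due to R. Hardt, L. Simon \cite{hs} and N. Smale \cite{smale} for $n=8$, to O. Chodosh, C. Mantoulidis, F. Schulze \cite{cms1} for $n=9,10$, and to these authors with Z. Wang \cite{cmsw} for $n=11$.

In the second range $n$ is arbitrary and $k$ is small. The minimal slicings of Schoen and Yau \cite{sy2} have singular sets of codimension at least three, which gives $(*)$ for $k=2$, and with it the positive mass theorem. Following work of Y. Bi, T. Hao, S. He, Y. Shi and J. Zhu \cite{bhhsz}, S. Brendle and Y. Wang \cite{bw} found another proof of the positive mass theorem, in which the singular set is blown up conformally. Bi and Zhu \cite{bz} adapted this idea to closed manifolds, and R. Jia \cite{jia} extended it to torsion classes in dimension two. In \cite{bz} and \cite{jia} the slices are smooth outside codimension seven. Their constructions therefore end on a smooth manifold when $k\le 6$, although the theorems there are stated only for descent to surfaces.

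The objects which we pass from one dimension to the next are called {\it boxes}. A box is a smooth open manifold $\Sig$ with a weight $\rho$ and functions $h_i$ with values in $[-\infty,\infty]$. The set where all $h_i$ are finite must be relatively compact, and on it we require
\[ R-2\Delta\log\rho-|\nabla\log\rho|^2+\sum_i\big(h_i^2-2|\nabla h_i|\big)\ge\kappa>0 .\]
The next slice is a hypersurface whose weighted mean curvature is prescribed by the last function, that is, a $\mu$-bubble in the sense of M. Gromov \cite{gromov}. If its singular set misses the common zero set of the remaining functions, we make these functions blow up near the singular set. The result is again a box, and no singularities are carried along.

To separate the singular set from the zero set when $k\le 10$ we want the generic dimension bound of \cite{cmsw}. That bound is proved for area minimizers and not for $\mu$-bubbles. We bridge the gap with a fixed point argument, which alters the prescribed mean curvature so that it vanishes near the singular sets of its own minimizers. When $k=11$ a set of length zero survives. We cut it out along a mean convex boundary, double the remaining manifold, and map the second copy into a ball. This does not change the homology class.

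Here are the main theorems. The empty manifold is allowed as a representative of the zero class.

\begin{thm}\label{thm:main}
Statement $(*)$ holds for $2\le k\le 11$ and every $n>k$. For $k\le 10$ the representative may be taken to be immersed in $M$, with trivial normal bundle and with induced metric conformal to one of positive scalar curvature.
\end{thm}

This is a consequence of a statement about bordism.

\begin{thm}\label{thm:lip}
Let $M^n$ be a connected Riemannian manifold with $R\ge\kappa>0$, let $n>k$, and let $X^k$ be a regular fiber of a smooth proper Lipschitz map $M\to\R^{n-k}$.
\begin{enumerate}
\item[(a)] If $2\le k\le 10$, then $X$ is framed cobordant in $M$ to a closed submanifold whose induced metric is conformal to one of positive scalar curvature.
\item[(b)] If $k=11$ and $M$ is oriented (respectively spin), then the oriented (respectively spin) bordism class of $X\to M$ contains a manifold of positive scalar curvature.
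\end{enumerate}
\end{thm}

The last theorem concerns conjectures of J. Rosenberg \cite{ros} and of Rosenberg and S. Stolz \cite{rs1}. No assumption is made on the fundamental group.

\begin{thm}\label{thm:stab}
Let $X^k$ be a closed connected manifold which has no metric of positive scalar curvature. Assume either that $5\le k\le 10$, or that $k=11$ and $X$ is spin or is orientable with non-spin universal cover. Then for every $q$ the manifold $X\times T^q$ has no metric of positive scalar curvature. Moreover $X\times\R$ has no complete metric with $R>0$, and $X\times\R^2$ has no complete metric with $R\ge 1$.
\end{thm}

For these conjectures in total dimension at most $7$ see \cite{rade} and \cite{crz}. J. Xu \cite{xu} has announced the statement about tori for oriented $X$ with $\chi(X)=0$ and $k\ge5$, by a different method; compare \cite{lebrun} for $k=4$. We do not use that work.

One expects $(*)$ to hold for every $k$, and we have not been able to prove this for any $k\ge 12$. The restriction in Theorem \ref{thm:main} comes only from the number $10$ in Theorem B below. The difficulties in raising that number are discussed in the introduction of \cite{cmsw}.

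Several of our tools come from earlier work. Potentials with poles on the singular set, and the choice of level sets in general position to it, are taken from \cite{bhhsz}, \cite{bw} and \cite{bz}. Letting the prescribed mean curvature blow up in front of a bad region is the shielding of M. Lesourd, R. Unger and S.-T. Yau \cite{luy}. Deleting a neighborhood of the singular set and doubling was proposed by U. Christ and J. Lohkamp \cite{cl}. The fact that generic singular sets have length zero when $n=12$ was used in \cite{bhhsz} for the Geroch conjecture.

\section{\bf Terminology and statements of the slicing theorems}

For a smooth positive function $\rho$ and a smooth function $h$ on a Riemannian manifold we write
\[ \Delta_\rho u=\rho^{-1}\mathrm{div}(\rho\nabla u),\qquad
R_\rho=R-2\Delta\log\rho-|\nabla\log\rho|^2,\qquad
D(h)=h^2-2|\nabla h| .\]
For positive functions $u,W$, direct calculation gives
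\begin{equation}\label{eq:weight}
R_{\rho uW}=R_\rho-2\frac{\Delta_\rho u}{u}-2\frac{\Delta_\rho W}{W}+|\nabla\log u-\nabla\log W|^2
\end{equation}
and
\begin{equation}\label{eq:product}
\frac{\Delta_\rho(uW)}{uW}=\frac{\Delta_\rho u}{u}+\frac{\Delta_{\rho u^2}W}{W}.
\end{equation}

An {\it extended function} is a continuous function with values in $[-\infty,\infty]$ which is smooth where it is finite. We say that it is {\it admissible} on a set $\Om$ if it is finite there and for every $a>0$ there is a constant $C_a$ with $|\nabla h|\le ah^2+C_a$ on $\Om$.

\begin{defn}
Let $M^n$ be a Riemannian manifold and $k\le j\le n$. A {\bf $k$-box of dimension $j$} consists of a submanifold $\Sig^j\subset M$ without boundary and with framed normal bundle, a smooth weight $\rho>0$ on $\Sig$, extended functions $h_0,\ldots,h_{j-k}$ on $\Sig$, and a finite union $T$ of compact balls in $M$. With $\Om$ denoting the set where all $h_i$ are finite, we require:
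\begin{enumerate}
\item[(i)] $\Om$ has compact closure in $\Sig$, and each $h_i$ is admissible on $\Om$;
\item[(ii)] $h_0\ge0$, and $h_0=0$ outside $T$;
\item[(iii)] $R_\rho+\sum_{i=0}^{j-k}D(h_i)$ has a positive lower bound on $\Om$.
\end{enumerate}
\end{defn}

The metric on $\Sig$ is the induced one and need not be complete. For $k\le10$ we will always have $T=\emptyset$ and $h_0=0$.

\begin{rem}\label{rem:open}
On $\Om$ the function $R_\rho$ is bounded and $D(h_i)\ge\frac12h_i^2-C$. Hence (iii) persists if a term $D(h_i)$ is replaced by $\min\{D(h_i),A\}-\e$ with $A$ large and $\e$ small. It also persists if a function of small $C^1$ norm is added to $h_i$. The same holds with any bounded function in place of $R_\rho$.
\end{rem}

A {\it fiber} of a box is the preimage in $\Om$ of a regular value of $(h_1,\ldots,h_{j-k})$; for $j=k$ it is $\Om$ itself. It is a $k$-dimensional submanifold of $M$, framed by $dh_1,\ldots,dh_{j-k}$ followed by the framing of $\Sig$. Two framed submanifolds are {\it cobordant away from $T$} if their parts outside $T$ are joined by a framed cobordism which is closed in $(M\setminus T)\times[0,1]$ and relatively compact in $M\times[0,1]$. Any two fibers of a box are cobordant away from $T$. To see this, take the preimage of a generic path, and note that $h_0=\infty$ at all of its limit points outside $\Om$.

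Now let $N^{m+1}$ be a closed Riemannian manifold with a weight $\rho$, and let $h$ be smooth on $N$. An {\it $h$-bubble} is a minimizer, among all sets of finite perimeter, of
\[ \cA_h(E)=\int_{\p^*E}\rho-\int_Eh\rho .\]
Such minimizers exist. We take $E$ closed, with $\p E$ equal to the support of the perimeter measure. Then $\p E$ is a smooth hypersurface outside a closed set $S(E)$ with $\dim S(E)\le m-7$. Dimension always means Hausdorff dimension, and a set of negative dimension is empty. On the regular part we have $H+\p_\nu\log\rho=h$, where $\nu$ is the outward normal and $H=\mathrm{div}\,\nu$.

\begin{lem}\label{lem:descent}
Let $\Sig$ be the regular part of the boundary of an $h$-bubble. There is a smooth $u>0$ on $\Sig$ such that for every smooth $W>0$
\[ R^\Sig_{\rho uW}\ \ge\ R^N_\rho+D^N(h)-2\frac{\Delta^\Sig_\rho W}{W}.\]
\end{lem}

\begin{proof}
Let $\Ric_\rho=\Ric-\nabla^2\log\rho$. Stability says that
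\begin{equation}\label{eq:stable}
\int_\Sig V\varphi^2\rho\le\int_\Sig|\nabla\varphi|^2\rho,\qquad V=\Ric_\rho(\nu,\nu)+|A|^2+\p_\nu h,
\end{equation}
for $\varphi$ with compact support in $\Sig$. Hence each component carries a positive function $u$ with $-\Delta_\rho u\ge Vu$. On a compact component this is the first eigenfunction, and on a noncompact one it comes from the exhaustion argument of \cite{fs}. The Gauss equation, together with the identity $\Delta^Nf=\Delta^\Sig f+\nabla^2f(\nu,\nu)+H\p_\nu f$ for $f=\log\rho$, gives
\[ 2V=R^N_\rho-R^\Sig_\rho+|A|^2+h^2+2\p_\nu h .\]
The lemma now follows from (\ref{eq:weight}).
\end{proof}

We can now state the regularity theorem and the existence theorem. They are proved in Sections 3 and 4 respectively.

\begin{thm}\label{thm:reg}
Let $N^{m+1}$, $\rho$, $h$ be as above and let $\e>0$. There are smooth functions $\hat h$ and $W>0$ on $N$ and an $\hat h$-bubble $E$ with the following properties.
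\begin{enumerate}
\item[(a)] $S(E)=\emptyset$ if $m\le10$, and $\dim S(E)<m-10$ if $m\ge11$.
\item[(b)] $\min\{h,0\}\le\hat h\le\max\{h,0\}+\e$ and $\|\hat h-h\|_{L^1}\le\e$.
\item[(c)] On the regular part $\Sig$ of $\p E$ we have $D^N(\hat h)-2W^{-1}\Delta_\rho^\Sig W\ge D^N(h)-\e$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:exst}
Let $2\le k\le11$, and suppose that $\Sig_n=M$ carries a $k$-box with $T_n=\emptyset$. Then there are $k$-boxes on smooth submanifolds $\Sig_k\subset\Sig_{k+1}\subset\ldots\subset\Sig_n$ whose fibers are all cobordant away from $T_k$. If $k\le10$, then $T_k=\emptyset$. If $k=11$, the balls of $T_k$ are centered in $\bar\Om_n$, and the sum of their radii may be taken as small as we please.
\end{thm}

\section{\bf Compactness and regularity of bubbles}

In this section $N^{m+1}$ and $\rho$ are fixed. We assume $m\ge7$, since otherwise Theorem \ref{thm:reg} holds with $\hat h=h$ and $W=1$.

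We first recall some standard facts (see \cite{maggi}). Bubbles with $|h|\le\Lambda$ are almost minimizers of perimeter with uniform constants. A sequence of them has a subsequence which converges in $L^1$, together with the perimeter measures and the boundaries, and limits of singular points are singular. The same holds locally for blow-up sequences, whose limits are minimizing boundaries in $\R^{m+1}$. A boundary point which is touched from one side by a smooth domain is regular. If $E$ and $E'$ are $h$-bubbles, then so are $E\cap E'$ and $E\cup E'$, and the perimeter measures satisfy
\begin{equation}\label{eq:lattice}
\mu_{E\cap E'}+\mu_{E\cup E'}=\mu_E+\mu_{E'} .
\end{equation}

We also use the strict maximum principle of Simon \cite{simon}: if two nested minimizing boundaries in a Riemannian manifold meet, then their regular parts meet. In $\R^{m+1}$ the regular part of an entire minimizing boundary is connected \cite{bg}, so two nested entire minimizing boundaries which meet are equal. Finally we need two theorems about families.

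\begin{thmA}[{\cite[Theorem 1.5]{cms2}}]
For a family of minimizing boundaries in $\R^{m+1}$ with pairwise disjoint supports, the union of the singular sets has dimension at most $m-7$.
\end{thmA}

\begin{thmB}[{\cite[Theorem 1.4, Corollary 1.6]{cmsw}}]
Let $\cF$ be a family of minimizing boundaries with pairwise disjoint supports in a Riemannian manifold $U^{m+1}$, $m\ge 7$, whose singular sets lie in a common compact subset of $U$. Let $\mathfrak t$ be a Lipschitz function on the union of the supports which is constant on each of them. Then for almost every $t$, each member of $\cF$ on which $\mathfrak t=t$ is smooth if $m\le10$, and has singular set of dimension less than $m-10$ if $m\ge11$.
\end{thmB}

We let $\cS(h)$ be the union of the sets $S(E)$ over all $h$-bubbles $E$. It is compact. A compact set $Z\subset N$ is called {\it thin}, with constant $C_0$, if for all $x$ and all $0<r\le s$ the set $Z\cap B_s(x)$ can be covered by $C_0(s/r)^{m-6}$ balls of radius $r$. We write $Z^r$ for the closed $r$-neighborhood of $Z$.

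\begin{lem}\label{lem:thin}
If $|h|\le\Lambda$, then $\cS(h)$ is thin with a constant depending only on $N$, $\rho$ and $\Lambda$.
\end{lem}

\begin{proof}
We claim that there is $\gamma>0$ such that, whenever $|h|\le\Lambda$ and $s\le\gamma$, the set $\cS(h)\cap B_s(x)$ is covered by balls with radii $r_i\in[\gamma s,s/2]$ and $\sum r_i^{m-6}\le s^{m-6}$.

Suppose that $h_l,x_l,s_l$ violate this for $\gamma=1/l$, and rescale by $s_l^{-1}$ at $x_l$. Along a subsequence, the families of all rescaled $h_l$-bubbles converge to a compact family $\cF$ of entire minimizers, in the Hausdorff distance for subsets of $L^1_{loc}$. The family $\cF$ is closed under intersection and union and satisfies (\ref{eq:lattice}). If $E,E'\in\cF$ have a common boundary point, then by (\ref{eq:lattice}) it lies on the boundary of $E\cap E'$ or of $E\cup E'$. That set is nested with both $E$ and $E'$, so $\p E=\p E'$.

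Thus distinct boundaries in $\cF$ are disjoint. By Theorem A the compact set of their singular points in $\bar B_1$ is covered by finitely many open balls with radii $r_i\le1/4$ and $\sum(2r_i)^{m-6}\le1$. For large $l$ the doubled balls give a covering of the kind that was assumed not to exist. This proves the claim.

Now let $r<s\le\gamma$, and apply the claim repeatedly to every ball of radius greater than $r$. We end with radii in $(\gamma r,r]$ and $\sum r_i^{m-6}\le s^{m-6}$, so there are at most $(s/\gamma r)^{m-6}$ balls. The case $s>\gamma$ follows because $N$ is compact.
\end{proof}

The next lemma provides functions which are nearly superharmonic on every hypersurface of bounded mean curvature.

\begin{lem}\label{lem:pot}
Let $Z$ be thin with constant $C_0$, and let $\Lambda>0$. There are $c,C,\delta_1>0$, depending only on $N$, $C_0$ and $\Lambda$, and for $\delta<\delta_1$ there are smooth functions $v_\delta$ on $N$, such that:
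\begin{enumerate}
\item[(a)] $0\le v_\delta\le C$ and $|\nabla v_\delta|\le C\delta^{-1}$ on $N$, and $v_\delta\ge c$ on $Z^{4\delta}$;
\item[(b)] for every tangent hyperplane $P$, the quantity $\tr_P\nabla^2v_\delta+\Lambda|\nabla v_\delta|$ is at most $C\delta^3$ on $N$ and at most $-c\delta^{-2}$ on $Z^{4\delta}$;
\item[(c)] $v_\delta+|\nabla v_\delta|=O(\delta^3)$ outside any fixed neighborhood of $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p=m-3$, let $d$ be the distance from a point $x$, and put $G=\delta^p(\delta^2+d^2)^{-p/2}$. Near $x$ we have $\tr_P\nabla^2d^2\ge2m-Cd^2$ and $|\nabla d^2|=2d$. Therefore
\[ \tr_P\nabla^2G+\Lambda|\nabla G|\le p\,\delta^p(\delta^2+d^2)^{-p/2-1}\big(p+2-m+Cd^2+\Lambda d\big).\]
Fix $r_0$, less than half the injectivity radius, so that the last factor is at most $-1/2$ for $d\le r_0$. Let $G_x$ be $G$ times a fixed cutoff function which is $1$ for $d\le r_0$ and $0$ for $d\ge2r_0$. Where $d\ge r_0$, the $C^2$ norm of $G_x$ is at most $C\delta^p$.

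Let $\{x_i\}$ be a maximal $\delta$-separated subset of $Z$, and set $v_\delta=\sum G_{x_i}$. A ball of radius $2^l\delta$ contains at most $C2^{l(m-6)}$ of the $x_i$. Summing over dyadic annuli gives the upper bounds in (a). There are at most $C\delta^{6-m}$ points in all and $\delta^{6-m}\delta^p=\delta^3$, which gives (c) and the first bound in (b). Each point of $Z^{4\delta}$ is within $5\delta$ of some $x_i$, and that term gives the two remaining bounds.
\end{proof}

If $\Sig$ is a hypersurface with $|H|+|\nabla\log\rho|\le\Lambda$, then $\Delta^\Sig_\rho v_\delta$ is bounded above by the quantity in (b) with $P=T\Sig$. This is how we will mostly use the lemma.

We now make $h$ vanish near the singular set. It is not enough to cut $h$ off near $\cS(h)$, because the singular set then moves. We use a fixed point instead.

\begin{prop}\label{prop:fixed}
Let $h$ be smooth. For all small $\delta$ there are a smooth function $\theta:N\to[0,1]$ and a thin set $Z$ such that $\theta=1$ outside $Z^\delta$, $|\nabla\theta|\le C\delta^{-1}$, and $\theta=0$ near $\cS(\theta h)$. The constant $C$ and the thinness constant do not depend on $\delta$.
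\end{prop}

\begin{proof}
Take a finite partition of unity $\{\chi_i\}_{i\in I}$ with $\sum|\nabla\chi_i|\le C\delta^{-1}$, whose supports $K_i$ have diameter at most $\delta$. For $\lambda\in[0,1]^I$ put $\theta_\lambda=1-\sum\lambda_i\chi_i$, and let
\[ A_i=\{\lambda:\ \cS(\theta_\lambda h)\cap K_i\ne\emptyset\}.\]
These sets are closed. By compactness there is $\tau>0$ with the following property: if some $\lambda$ is within $\tau$ of $A_i$ for every $i$ in a subset $J\subset I$, then $\bigcap_{i\in J}A_i\neq\emptyset$.

By Brouwer's theorem there is a $\lambda$ with
\[ \lambda_i=\max\{0,\,1-\tau^{-1}\dist(\lambda,A_i)\}\qquad\text{for all }i,\]
where the right side is $0$ if $A_i$ is empty. Put $\theta=\theta_\lambda$. If $x\in\cS(\theta h)$, then $\lambda_i=1$ whenever $x\in K_i$, so $\theta=0$ near $x$.

Let $J=\{i:\lambda_i>0\}$, choose $\lambda'\in\bigcap_{i\in J}A_i$, and put $Z=\cS(\theta_{\lambda'}h)$. Every $K_i$ with $i\in J$ meets $Z$, so $\theta=1$ outside $Z^\delta$. Since $|\theta_{\lambda'}h|\le\sup|h|$, Lemma \ref{lem:thin} shows that $Z$ is thin with a constant independent of $\delta$.
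\end{proof}

\begin{prop}\label{prop:generic}
Suppose that $h$ is smooth and vanishes near $\cS(h)$. Then there is a smooth $\phi\ge0$ such that, for some arbitrarily small $t>0$, there is an $(h+t\phi)$-bubble satisfying (a) of Theorem \ref{thm:reg}.
\end{prop}

\begin{proof}
We may assume that $\cS=\cS(h)$ is nonempty. The functional $\cA_h$ is unchanged if $(g,\rho,h)$ is replaced by $(e^{2\omega}g,e^{-m\omega}\rho,e^{-\omega}h)$. We use this freedom to make $\Ric_\rho$ positive near $\cS$.

First arrange that $\rho=1$. After a second change by $\omega$, the new tensor $\Ric_\rho$ is given in terms of the old metric by
\[ \Ric+\nabla^2\omega-(\Delta\omega)g-(m+1)\,d\omega\otimes d\omega+|d\omega|^2g .\]
On a unit vector $e$ this is at least $\Ric(e,e)-\tr_{e^\perp}\nabla^2\omega-m|d\omega|^2$. Take $\omega=\delta v_\delta$, where $v_\delta$ is given by Lemma \ref{lem:pot} for $Z=\cS$. The expression is then at least $c\delta^{-1}-C$ on $\cS^{4\delta}$. Fixing a small $\delta$, we may assume that $\Ric_\rho\ge c_1g$ and $h=0$ on an open neighborhood $U$ of $\cS$, with $c_1>0$.

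Choose $\phi:N\to[0,1]$ which is $0$ on an open neighborhood $U'$ of $\cS$ and $1$ outside a compact subset of $U$. Let $h_t=h+t\phi$ and let $E_t$ be the largest $h_t$-bubble. For $s<t$ we have
\[ \cA_{h_s}(E_s\cap E_t)+\cA_{h_t}(E_s\cup E_t)\le\cA_{h_s}(E_s)+\cA_{h_t}(E_t).\]
So $E_s\cup E_t$ is an $h_t$-bubble, and $E_s\subset E_t$. Choose $t_0$ with $t_0\sup|\nabla\phi|<c_1$, and so small that the sets $S(E_t)$ for $0<t<t_0$ lie in a compact subset of $U'$. In $U'$ the $\p E_t$ are minimizing boundaries for the metric $\rho^{2/m}g$. The proposition will follow from Theorem B once we show that
\begin{equation}\label{eq:lip}
\dist(\p E_s,\p E_t)\ge c\,(t-s)\qquad\text{for }0<s<t<t_0 .
\end{equation}

Suppose first that the two boundaries meet. If they meet at a singular point, Simon's theorem applies in $U'$, so in any case their regular parts meet. A regular point of $\p E_s$ which lies on $\p E_t$ is regular for $\p E_t$, and since $h_s\le h_t$ the two boundaries coincide near it by Hopf's maximum principle. Hence $\p E_t$ contains a component $\Gamma$ of the regular part of $\p E_s$. On $\Gamma$ we have $h_s=h_t$, so $\phi=0$. Therefore $\Gamma\subset U$ and $\nabla h_s=0$ along $\Gamma$, and $V\ge c_1$ in (\ref{eq:stable}). Since $\cH^{m-2}(S(E_s))=0$, there are test functions on $\Gamma$ which tend to $1$ with energy tending to $0$. This contradicts (\ref{eq:stable}).

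Thus the distance $d$ in (\ref{eq:lip}) is positive, and we may assume it is small. We now argue as in Frankel's theorem \cite{frankel}. Let $\gamma$ be a shortest geodesic from $x\in\p E_s$ to $y\in\p E_t$. A ball about its midpoint touches both boundaries, so $x$ and $y$ are regular, and $\gamma'$ is the outward normal at both ends. The second variation of length gives $H(y)-H(x)\le-\int_\gamma\Ric(\gamma',\gamma')$. Adding the normal derivatives of $\log\rho$ we obtain
\[ h_t(y)-h_s(x)\le-\int_\gamma\Ric_\rho(\gamma',\gamma').\]
If $\gamma\subset U$, the left side is at least $-sd\sup|\nabla\phi|$ and the right side is at most $-c_1d$, contrary to the choice of $t_0$. So $\gamma$ leaves $U$, and $\phi(x)=\phi(y)=1$ because $d$ is small. The inequality then gives $t-s\le Cd$, which is (\ref{eq:lip}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
For small $\delta$ take $\theta$ and $Z$ from Proposition \ref{prop:fixed}. Apply Proposition \ref{prop:generic} to $\theta h$, and put $\hat h=\theta h+t\phi$ with $\|t\phi\|_{C^1}\le\delta$. This gives (a). The volume of $Z^\delta$ is at most $C\delta^7$, which gives (b).

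We have $D(\hat h)\ge D(h)-C\delta$ outside $Z^\delta$, and $D(\hat h)\ge D(h)-C\delta^{-1}$ on $Z^\delta$. The mean curvature of $\Sig$ is bounded independently of $\delta$, so Lemma \ref{lem:pot} applies with constants independent of $\delta$. Put $W=1+K\delta v_\delta$. For fixed $K$ and small $\delta$ we have $1\le W\le2$. Hence $-2W^{-1}\Delta^\Sig_\rho W$ is at least $cK\delta^{-1}$ on $\Sig\cap Z^\delta$, and at least $-CK\delta^4$ on all of $\Sig$. We get (c) by choosing first $K$ large and then $\delta$ small.
\end{proof}

\section{\bf Existence of smooth slicings}

The proof of Theorem \ref{thm:exst} needs two lemmas. The first trades an infinite value of $h$ for a barrier. The second produces an infinite value near a thin set.

\begin{lem}\label{lem:barrier}
{\rm(a)} Let $h$ be admissible on $\Om$ and let $A>0$. There is $L_0$ such that for all $L\ge3L_0$ and $\Lambda>0$ there is a smooth odd nondecreasing function $\eta$, constant on $[L+1,\infty]$, with $\eta(L)>\Lambda$ and $D(\eta\circ h)\ge\min\{D(h),A\}$ on $\Om$.

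{\rm(b)} For a smooth compact domain $B$ in a closed weighted manifold there is a constant $\Lambda_B$ with the following property. If $h>\Lambda_B$ on $B$ and $K$ is a compact subset of the interior of $B$, then for small $\e$ the bubble $E$ of Theorem \ref{thm:reg} contains $K$ in its interior. If instead $h<-\Lambda_B$ on $B$, then $E$ is disjoint from $K$.
\end{lem}

\begin{proof}
(a) Choose $L_0$ so that $L_0^2\ge2A$, and $|\nabla h|\le h^2/8$ where $|h|\ge L_0$. Let $\eta(t)=t$ on $[0,L_0]$, and require $0\le\eta'\le2\eta^2/t^2$ for $t\ge L_0$. This allows $1/\eta$ to decrease by almost $2/L_0-2/L>1/L_0$ on $[L_0,L]$, so $\eta(L)$ can be made as large as we like. Where $|h|\ge L_0$ we have $D(\eta\circ h)\ge\frac12\eta(h)^2\ge A$.

(b) Extend the outward normal of $B$ to a vector field $Y$ with $|Y|\le1$, and let $\Lambda_B=\sup\rho^{-1}|\mathrm{div}(\rho Y)|$. The weighted perimeter $P_\rho$ satisfies
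\[ P_\rho(E\cup B)-P_\rho(E)\le P_\rho(B)-P_\rho(E\cap B)\le\int_{B\setminus E}\mathrm{div}(\rho Y).\]
So if $h>\Lambda_B$ on $B$, every $h$-bubble contains $B$. By Theorem \ref{thm:reg}(b), as $\e\to0$ the $\hat h$-bubbles subconverge, together with their boundaries, to $h$-bubbles. This proves the first statement. The second follows by passing to complements.
\end{proof}

\begin{lem}\label{lem:shield}
Let $\Sig$ be a hypersurface of bounded mean curvature in a closed manifold $N^{m+1}$, $m\ge7$, with weight $\rho$. Let $h$ be an extended function on an open set $N_1\subset N$, whose restriction to $\Sig$ is admissible on a set $\Om\subset\Sig\cap N_1$. Let $Z\subset N_1$ be a thin set on which $h$ has no zero, and let $A,\e>0$.

Then there are a smooth function $W>0$ and an extended function $\mu\ge1$ on $N$ with the following properties. The set $\{\mu=\infty\}$ is a neighborhood of $Z$ contained in $\{h\ne0\}$. The function $h^*=\mu h$ is admissible on $\Om^*=\Om\cap\{\mu<\infty\}$. With all derivatives taken on $\Sig$,
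\[ D(h^*)-2\frac{\Delta_\rho W}{W}\ge\min\{D(h),A\}-\e\qquad\text{on }\Om^* .\]
\end{lem}

\begin{proof}
Fix a neighborhood $U\subset N_1$ of $Z$ on which $|h|\ge c_0>0$. Let $C_a$ be the constant of admissibility for $a=1/100$. Choose $C_1$ so that $\frac1{20}x^2-2C_ac_0^{-1}|x|\ge-C_1$ for all real $x$.

We apply Lemma \ref{lem:pot} twice. First put $W_0=1+\delta_0v_{\delta_0}$, and fix $\delta_0$ so small that $Z^{4\delta_0}\subset U$ and
\begin{equation}\label{eq:w0}
-2\frac{\Delta_\rho W_0}{W_0}\ge A+C_1\ \text{ on }\Sig\cap Z^{4\delta_0},\qquad -2\frac{\Delta_\rho W_0}{W_0}\ge-\frac\e2\ \text{ on }\Sig .
\end{equation}
Next apply the lemma with a value of $\Lambda$ suited to the weight $\rho W_0^2$. For $\delta\ll\delta_0$ put
\[ w=1+\delta^{-2}v_\delta,\qquad W=W_0\sqrt w,\qquad\psi=w^{2/3},\qquad \mu=\psi/\zeta .\]
Here $\zeta:N\to[0,1]$ is smooth, is $0$ on $Z^\delta$ and $1$ outside $Z^{3\delta}$, and has $|\nabla\zeta|\le\delta^{-1}$. Since $\Delta_{\rho W_0^2}w\le C\delta$, formula (\ref{eq:product}) gives
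\begin{equation}\label{eq:gain}
-2\frac{\Delta_\rho W}{W}\ge-2\frac{\Delta_\rho W_0}{W_0}-C\delta+\frac12|\nabla\log w|^2,
\end{equation}
and the last term equals $\frac98|\nabla\log\psi|^2$.

On $\Om^*\cap U$ we have
\begin{equation}\label{eq:grad}
|\nabla h^*|\le\mu|\nabla h|+|h^*|\,|\nabla\log\psi|+(h^*)^2\frac{|\nabla\zeta|}{\psi|h|}.
\end{equation}
The first term on the right is at most $\frac1{100}(h^*)^2+C_ac_0^{-1}|h^*|$. Twice the second term is at most $\frac89(h^*)^2+\frac98|\nabla\log\psi|^2$. The third term is at most $C\delta^{1/3}(h^*)^2$, because $\psi\ge c\delta^{-4/3}$ on $Z^{3\delta}$. As $\frac19-\frac1{50}>\frac1{20}$, we find for small $\delta$ that
\[ D(h^*)+\tfrac98|\nabla\log\psi|^2\ge-C_1\qquad\text{on }\Om^*\cap U .\]
With (\ref{eq:w0}) and (\ref{eq:gain}) this proves the asserted inequality on $Z^{4\delta_0}$.

Outside $Z^{4\delta_0}$ we have $\zeta=1$, and $\psi\to1$ in $C^1$ as $\delta\to0$ by Lemma \ref{lem:pot}(c). So there $D(h^*)\ge D(h)-o(1)(1+h^2)$. Since $D(h)\ge\frac12h^2-C$, the inequality again follows from (\ref{eq:w0}) and (\ref{eq:gain}) when $\delta$ is small.

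It remains to check admissibility, with $\delta$ now fixed. This is clear outside $U$, where $\mu=\psi$ is smooth. In $U$, (\ref{eq:grad}) shows that $\nabla h^*$ is bounded where $h^*$ is bounded. If $|h^*|\to\infty$ along a sequence, then along a subsequence either $|h|\to\infty$, or $h$ stays bounded and $\zeta\to0$. In the second case $\mu\to\infty$ and $|\nabla\zeta|\le C\sqrt\zeta\to0$. In both cases (\ref{eq:grad}) gives $|\nabla h^*|/(h^*)^2\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exst}]
We use downward induction on the dimension. Suppose we are given a $k$-box $(\Sig,\rho,h_0,\ldots,h_q,T)$ of dimension $m+1=k+q$, with $q\ge1$.

{\it The hypersurface.} Choose a smooth compact domain $\Sig^0\subset\Sig$ whose interior contains $\bar\Om$. Let $N$ be its double, and extend the metric and $\rho$ from $\Sig^0$ to $N$ in any smooth way. Take $L_0$ from Lemma \ref{lem:barrier}(a) for $h_q$ and a large $A$. Compose $h_q$ with a smooth odd nondecreasing function which is the identity on $[0,4L_0+1]$ and constant near $\infty$, and extend the result to a smooth function $f$ on $N$.

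Choose $L\in(3L_0,4L_0)$ so that $\pm L$ are regular values of $f$, and let $B_\pm=\{\pm f\ge L\}$. Take $\eta$ with $\eta(L)>\Lambda_{B_\pm}$. Then $\eta\circ f=\eta\circ h_q$ on $\Sig^0$. Apply Theorem \ref{thm:reg} to $\eta\circ f$ with a small $\e$, obtaining $\hat h$, $E$ and $W$. By Lemma \ref{lem:barrier}(b),
\begin{equation}\label{eq:between}
\{f\ge L+1\}\subset\mathrm{int}\,E,\qquad E\cap\{f\le-L-1\}=\emptyset .
\end{equation}

Let $\Sig'$ be the regular part of $\p E$ in the interior of $\Sig^0$, framed by the inward normal of $E$ followed by the framing of $\Sig$. By (\ref{eq:between}), $h_q$ is finite on $\Sig'$. Restricting a function to $\Sig'$ can only increase $D$. So Remark \ref{rem:open} and Theorem \ref{thm:reg}(c) give a constant $\kappa>0$ with
\begin{equation}\label{eq:pos}
R^N_\rho+D^N(\hat h)-2\frac{\Delta^{\Sig'}_\rho W}{W}+\sum_{i=0}^{q-1}D^{\Sig'}(h_i)\ge\kappa\qquad\text{on }\Sig'\cap\Om .
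\end{equation}
The first three terms are bounded, so Remark \ref{rem:open} applies to this inequality as well.

{\it General position.} Let $S=S(E)\cap\bar\Om$ and $F=(h_1,\ldots,h_{q-1})$. The map $F$ has $m-k$ components and is locally Lipschitz where it is finite. If $k\le10$, Theorem \ref{thm:reg}(a) shows that $S\cap F^{-1}(y)$ is empty for almost every $y$. If $k=11$, it shows, with the coarea inequality, that $\cH^1(S\cap F^{-1}(y))=0$ for almost every $y$. Choose such a $y$ near $0$ which is a regular value of $F$ on $\Om$ and on $\Sig'\cap\Om$, and replace $F$ by $F-y$.

If $k\le10$ put $T'=\emptyset$. If $k=11$, cover the compact set $S\cap F^{-1}(0)$ by finitely many open balls of $M$, centered on it, whose radii have a small sum. Let $T'$ be the union of $T$ with the closures of these balls. Add to $h_0$ a nonnegative function of small $C^1$ norm which is supported in these balls and positive on $S\cap F^{-1}(0)$.

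In either case (\ref{eq:pos}) still holds with a smaller $\kappa$, and $h_0,\ldots,h_{q-1}$ have no common zero on $S$.

{\it Removing the singular set.} For small $c_0$ the compact sets $Z_i=S\cap\{|h_i|\ge c_0\}$, $0\le i<q$, cover $S$. They are thin by Lemma \ref{lem:thin}. For each $i$ with $Z_i\neq\emptyset$ in turn, apply Lemma \ref{lem:shield} to $h_i$ and $Z_i$ with the weight $\rho W^2$. Replace $h_i$ by $h_i^*$, and multiply $W$ by the function which the lemma provides. By (\ref{eq:product}) and Remark \ref{rem:open}, each step preserves (\ref{eq:pos}), with a smaller $\kappa$, on the set where the functions are still finite.

Let $\Om'\subset\Sig'\cap\Om$ be this set after the last step. It avoids a neighborhood of $S$, so it has compact closure in $\Sig'$. With $u$ from Lemma \ref{lem:descent}, we conclude that $(\Sig',\rho uW,h_0,\ldots,h_{q-1},T')$ is a $k$-box of dimension $m$.

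{\it The fibers.} Consider the framed $(k+1)$-manifold $Y=(\Om\cap F^{-1}(0))\setminus T'$, with $F$ as it was before the singular set was removed. It misses $S$ and is transverse to $\Sig'$. The factors $\mu$ are positive and finite along $Y$. Hence $Y\cap\p E$ is the part outside $T'$ of a fiber of the new box, with a homotopic framing.

Let $L'>L+1$ be a regular value of $h_q$ on $\Om\cap F^{-1}(0)$. By (\ref{eq:between}), the set $Y\cap E\cap\{h_q\le L'\}$ lies in $\{|h_q|\le L'\}$, so it is closed in $M\setminus T'$ and relatively compact in $M$. Its boundary consists of $Y\cap\p E$ and $Y\cap\{h_q=L'\}$. The latter is the part outside $T'$ of a fiber of the old box. So the fibers are cobordant away from $T'$, and the induction is complete.
\end{proof}

\section{\bf Applications to positive scalar curvature}

All three theorems of the introduction follow from the next one.

\begin{thm}\label{thm:box}
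Suppose that a connected Riemannian manifold $M^n$ carries a $k$-box with $\Sig=M$ and $T=\emptyset$, and let $X$ be a fiber. Then conclusions (a) and (b) of Theorem \ref{thm:lip} hold for $X$.
\end{thm}

\begin{proof}
Let $(\Sig,\rho,h_0,T)$ be the box of dimension $k$ given by Theorem \ref{thm:exst}. If $k\le10$, then $h_0=0$, so $\Sig=\Om$ is closed and is framed cobordant to $X$. The scalar curvature of $\rho^{2/(k-1)}g$ is a positive multiple of $R_\rho+\frac1{k-1}|\nabla\log\rho|^2$, which is positive. This proves (a).

Now let $k=11$. Two small balls which meet lie in a ball whose radius is the sum of theirs. So $T$ is contained in finitely many disjoint small closed balls. Since $M$ is connected, these lie in the interior $O$ of a single embedded closed $n$-disc. We may take $\p O$ transverse to the cobordism between $X$ and $\Om$ and to its two ends. We need the following.

\begin{prop}\label{prop:cut}
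There is a smooth compact domain $\Om_0\subset\Om$ which contains $\Om\setminus O$ in its interior, and which admits a metric of positive scalar curvature with strictly mean convex boundary.
\end{prop}

\begin{proof}
Embed a neighborhood of $\bar\Om$ in a closed weighted manifold $N^{11}$ as before, and extend $h_0$ by $+\infty$. Apply Lemma \ref{lem:barrier}(a) with a regular value $L$ of $h_0$, and with $\eta(L)>\Lambda_{B_+}$ for $B_+=\{h_0\ge L\}$. This gives a smooth function $\tilde h=\eta\circ h_0\ge0$ with $R_\rho+D(\tilde h)\ge\kappa>0$ on $\Om$.

The set $\Om\setminus O$ is a compact subset of the open set $\Om\setminus T$, on which $\tilde h=0$. Choose a smooth compact domain $B_-\subset\Om\setminus T$ whose interior contains $\Om\setminus O$. Choose a smooth function $b\ge0$, supported in $\Om\setminus T$, with $b>\Lambda_{B_-}$ on $B_-$.

Apply Theorem \ref{thm:reg} to $\tilde h-b$. Here $m=10$, so $E$ is smooth. Let $\Om_0$ be the closure of $N\setminus E$. For small $\e$, Lemma \ref{lem:barrier}(b) shows that $\Om\setminus O\subset\mathrm{int}\,\Om_0$ and $\Om_0\subset\Om$. Put $\ell=\tilde h+2\e$. With respect to the outward normal $\nu$ of $\Om_0$ we have
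\begin{equation}\label{eq:mean}
H+\p_\nu\log\rho=-\hat h\ge\e-\ell .
\end{equation}

For a $C^1$ function $u\ge0$ on $\Om_0$, compare $E$ with $E\cup\{u>t\}$ and integrate in $t$. The coarea formula gives
\begin{equation}\label{eq:trace}
\int_{\p\Om_0}u\rho\le\int_{\Om_0}\big(|\nabla u|-\hat hu\big)\rho .
\end{equation}
Taking $u=\ell\xi^2$ we find
\[ 2\int_{\p\Om_0}\ell\xi^2\rho\le\int_{\Om_0}\Big(4|\nabla\xi|^2+\big(2|\nabla\ell|+\ell^2-2\hat h\ell\big)\xi^2\Big)\rho .\]
Write $\varphi=\sqrt\rho\,\xi$ and integrate by parts. Using (\ref{eq:mean}) and $D(\ell)\ge D(\tilde h)$, we obtain
\begin{align*}
&\int_{\Om_0}\big(4|\nabla\varphi|^2+R\varphi^2\big)+2\int_{\p\Om_0}(H-\e)\varphi^2\\
&\qquad=\int_{\Om_0}\big(4|\nabla\xi|^2+R_\rho\xi^2\big)\rho+2\int_{\p\Om_0}(H+\p_\nu\log\rho-\e)\xi^2\rho
\ \ge\ \int_{\Om_0}(\kappa-e)\varphi^2 ,
\end{align*}
where $e=2\ell(\ell-\hat h)$. As $\e\to0$, the function $e$ stays bounded and tends in $L^1$ to $2\tilde hb=0$. So it tends to $0$ in $L^{11/2}$.

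By (\ref{eq:trace}), the extension of $u$ by zero has $BV$ norm at most $C\|u\|_{W^{1,1}(\Om_0)}$, with $C$ independent of $\e$. Applying the Sobolev inequality of $N$ to $u=|\varphi|^{20/9}$, we get $\|\varphi\|^2_{L^{22/9}}\le C\int_{\Om_0}(|\nabla\varphi|^2+\varphi^2)$ uniformly in $\e$. By H\"older's inequality, $\int|e|\varphi^2\le\int(\frac49|\nabla\varphi|^2+\frac\kappa2\varphi^2)$ when $\e$ is small. Thus the form
\[ \int_{\Om_0}\Big(\frac{40}9|\nabla\varphi|^2+R\varphi^2\Big)+2\int_{\p\Om_0}(H-\e)\varphi^2 \]
is positive definite. Note that $\frac{40}9=\frac{4(k-1)}{k-2}$. Let $\varphi>0$ be the first eigenfunction on each component. Then $-\frac{40}9\Delta\varphi+R\varphi>0$, and $\frac{20}9\p_\nu\varphi+H\varphi=\e\varphi>0$ on the boundary. So $\varphi^{4/9}g$ is the required metric.
\end{proof}

We return to the proof of (b). By the doubling theorem of Gromov and Lawson \cite[Theorem 5.7]{gl1}, the double $P$ of $\Om_0$ has a metric of positive scalar curvature. The framing gives $\Om_0$ an orientation (respectively a spin structure), and this extends to $P$.

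Since $\p\Om_0\subset O$ and $\bar O$ is a disc, the inclusion of $\Om_0$ extends to a map $P\to M$ which sends the second copy of $\Om_0$ into $\bar O$. We have $\Om_0\setminus O=\Om\setminus O$, so $P$ and $X$ have the same class in the bordism group of the pair $(M,\bar O)$. Their classes in the bordism group of $M$ therefore differ by the class of a closed $11$-manifold mapped to a point. In the spin case this class is zero, because the spin bordism group of a point vanishes in dimension $11$. In the oriented case it contains a manifold of positive scalar curvature \cite{gl2}, which we add to $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
Let $\beta(t)=t/(1-t^2)^2$ for $|t|<1$, and $\beta(t)=\pm\infty$ for $\pm t\ge1$. If $f_1,\ldots,f_{n-k}$ are the components of the given map, put $h_i=\tau\beta(\tau f_i)$. These functions are admissible, the set where they are all finite is relatively compact, and $D(h_i)\ge-C\tau^2$. For small $\tau$ they form a box with $\rho=1$ and $h_0=0$, and $X$ is one of its fibers. Now apply Theorem \ref{thm:box}.
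\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The classes $\alpha_i$ define a smooth map $M\to T^{n-k}$ whose regular fibers, suitably oriented, represent $\sigma_k$. Pull back the covering $\R^{n-k}\to T^{n-k}$. This gives a covering of $M$ with a proper Lipschitz map to $\R^{n-k}$. Apply Theorem \ref{thm:lip} to each of the finitely many components which meet a given regular fiber, and project to $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Assuming that one of the three metrics exists, we first find a box on some $M=X\times\R^q$ whose fiber is framed cobordant to $X\times\{0\}$. For $X\times T^q$ we use the covering as above.

For $X\times\R$, let $f$ be a smoothing of the signed distance from $X\times\{0\}$, scaled so that $|\nabla f|\le1$. Put $h_1=\eta\circ f$, where $\eta$ is odd and increasing. We take $\eta'$ so small on $[-2,2]$ that $2\eta'(f)<R$ where $|f|\le2$. For $t\ge2$ we let $\eta'=c\eta^{3/2}$, with $0<c\le\frac12\eta(2)^{1/2}$, until $\eta$ becomes infinite. Then $D(h_1)\ge0$ where $|f|\ge2$, and we have a box. Its fiber separates the two ends.

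For $X\times\R^2$, let $M$ be the infinite cyclic cover of $X\times(\R^2\setminus\{0\})$. Let $\vartheta$ be the angle, and let $f$ be a smoothing of the distance from $X\times\{0\}$. Put $h_1=\tau\beta(\tau f-2)$ and $h_2=\tau'\beta(\tau'\vartheta)$, choosing first $\tau$ and then $\tau'$ small. This is a box, and its fiber separates the two ends of the product of $X$ with a ray.

Now apply Theorem \ref{thm:box}. If $5\le k\le10$, we get a cobordism $V$ from a manifold $P$ of positive scalar curvature to $X$. It has a retraction $p:V\to X$, and $TV$ is stably isomorphic to $p^*TX$. We may assume $P\ne\emptyset$ by removing a disc from $V$. Since $\dim V\ge6$, surgeries in the interior make $p$ $3$-connected \cite[Theorem 1.2]{wall}. The inclusion $X\to V$ is then $2$-connected, so $X$ is obtained from $P$ by surgeries of codimension at least three. Such surgeries preserve positive scalar curvature (\cite{gl2}, \cite{sy1}), and we have a contradiction.

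If $k=11$, we use the bordism theorem \cite[Theorem 4.1]{rs2}. It applies to a closed connected manifold of dimension at least $5$ which is spin, or is oriented with non-spin universal cover. It states that such a manifold admits positive scalar curvature if its class in the spin (respectively oriented) bordism of $B\pi_1$ contains a manifold which does. Conclusion (b) provides such a manifold for $X$, and we again have a contradiction.
\end{proof}

\end{document}
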